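\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\MR}{\mathbb{MR}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\BP}[1]{BP\langle #1\rangle}
\newcommand{\BPR}[1]{BP\mathbb{R}\langle #1\rangle}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\uH}{\underline{H}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator*{\colim}{colim}

\title{Integral Tate blueshift for Real truncated Brown--Peterson spectra}
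\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the parametrized $\Sigma_2$-Tate construction of $\BPR{n}$ is a product of regular representation suspensions of the $2$-completion of $\BPR{n-1}$, for every $n\geq 1$. No chromatic localization is involved. The splitting of Li, Lorman, and Quigley for Real Johnson--Wilson theory follows by $K(n-1)$-localization. The same argument works nonequivariantly at every prime, and proves the conjecture of Davis, Johnson, Klippenstein, Mahowald, and Wegmann on $\BP{n}^{tC_p}$. We also determine the finite groups for which such a splitting exists, and show that the equivariant splitting fails for the ordinary Tate construction. The main tools are the Tate-valued Frobenius and a vanishing line for a Koszul complex.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{History, motivation, and main results}

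Let a finite group $G$ act trivially on a spectrum $Z$. The Tate construction $Z^{tG}$ often has lower chromatic height than $Z$. The most precise form of this \emph{blueshift} is a splitting of $Z^{tG}$ into copies of a familiar spectrum of lower height. The following splittings are the closest to ours.
\begin{enumerate}
\item[\textbf{1984:}] Davis and Mahowald \cite{DM84} split the $\Sigma_2$-Tate constructions of $ko$ and $\BP{1}$ into suspensions of $H\Z_2$.
\item[\textbf{1986:}] Davis, Johnson, Klippenstein, Mahowald, and Wegmann \cite[Conjecture 1.2]{DJKMW86}, correcting a conjecture in \cite{DM84}, predicted that
\begin{equation}\label{eq:conj}
\BP{n}^{tC_p}\simeq \prod_{k\in\Z}\Sigma^{2k}\BP{n-1}^\wedge_p .
\end{equation}
(We use the formulation in \cite[Section 2]{AMS98}.) They proved the case $n=2$. To our knowledge, the cases $n\geq 3$ have remained open.
\item[\textbf{1998:}] Ando, Morava, and Sadofsky \cite{AMS98} treated all $n$ after $K(n-1)$-localization, where $E(n)^{tC_p}$ becomes a completed wedge of suspensions of $E(n-1)$.
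\item[\textbf{2019:}] Bailey and Ricka \cite{BR19} split $\mathit{tmf}^{t\Sigma_2}$ into suspensions of $ko^\wedge_2$. Li, Lorman, and Quigley \cite{LLQ19} proved the Real analog of the theorem of Ando, Morava, and Sadofsky: $ER(n)^{t\Sigma_2}$ splits into suspensions of $ER(n-1)$ after $K(n-1)$-localization. They raised the problem of finding a connective version \cite[Section 1.4]{LLQ19}.
\end{enumerate}
Thus the integral splittings stop at height two, while the splittings known at all heights see a single chromatic layer. We remove the localization at every height.

\begin{thmx}[Integral Real blueshift, Theorem \ref{thm:main}]\label{thmA}
For every $n\geq 1$ there is an equivalence of genuine $C_2$-spectra
\[
\prod_{k\in\Z}\Sigma^{k\rho}\BPR{n-1}^\wedge_2\ \simeq\ \BPR{n}^{t_{C_2}\Sigma_2}.
\]
It takes the unit of the $k$-th factor to $x^{-k}$. Here $\rho$ is the regular representation of $C_2$, $(-)^{t_{C_2}\Sigma_2}$ is the parametrized Tate construction, and $x$ is the Euler class.
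\end{thmx}

Passing to fixed points gives an integral statement about the ordinary Tate construction, whose $K(n-1)$-localization is the main splitting of \cite{LLQ19}.

\begin{thmx}[Blueshift for fixed points, Section \ref{ss:fixed}]\label{thmB}
Let $n\geq 1$.
\begin{enumerate}
\item There is an equivalence
\[
\bigl(\BPR{n}^{t\Sigma_2}\bigr)^{hC_2}\simeq\prod_{k\in\Z}\bigl(\Sigma^{k\rho}\BPR{n-1}^\wedge_2\bigr)^{hC_2}.
\]
The natural map from $(\BPR{n}^{C_2})^{t\Sigma_2}$ to this spectrum has cofiber a wedge of suspensions of $H\F_2$.
\item Let $n\geq 2$ and $\lambda_{n-1}=2^{n+1}(2^{n-2}-1)+1$. Localization gives the equivalence of Li, Lorman, and Quigley\footnote{We index the wedge as in the introduction of \cite{AMS98}, so that it corresponds to Laurent series in $x$.}
\[
L_{K(n-1)}\bigl(ER(n)^{t\Sigma_2}\bigr)\simeq L_{K(n-1)}\Bigl(\lim_i\bigvee_{j\geq -i}\Sigma^{(1-\lambda_{n-1})j}ER(n-1)\Bigr).
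\]
\end{enumerate}
\end{thmx}

Forgetting the $C_2$-action in Theorem \ref{thmA} proves \eqref{eq:conj} at the prime $2$. Our argument also applies at odd primes.

\begin{thmx}[Integral complex blueshift, Theorem \ref{thm:groups}]\label{thmC}
The conjecture \eqref{eq:conj} holds for all primes $p$ and all $n\geq 1$. More generally, suppose that $G$ has a Sylow $p$-subgroup of order $p$, and that its normalizer induces exactly $d$ automorphisms of it. Then
\[
\BP{n}^{tG}\simeq\prod_{k\in\Z}\Sigma^{2dk}\BP{n-1}^\wedge_p .
\]
\end{thmx}

Neither the use of the parametrized Tate construction nor the condition on $G$ can be dropped.

\begin{thmx}[Failure of integral blueshift, Section \ref{sec:failure}]\label{thmD}
Let $n\geq 1$.
\begin{enumerate}
\item The unit $S^0\to\BPR{n}^{t\Sigma_2}$ of the ordinary Tate construction does not extend to a map of $C_2$-spectra out of $\BPR{n-1}$.
\item If $p^2$ divides $|G|$, then the unit of $\BP{n}^{tG}$ does not extend over $\BP{n-1}$, and $\BP{n}^{tG}$ is not a product of suspensions of $\BP{n-1}^\wedge_p$.
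\end{enumerate}
\end{thmx}

\begin{rem}
If $p$ does not divide $|G|$, then $\BP{n}^{tG}=0$. So Theorems \ref{thmC} and \ref{thmD} decide the existence of a splitting for every finite group. Part (1) of Theorem \ref{thmD} contrasts with the periodic case, where the ordinary and parametrized constructions agree \cite[Section 5.2]{LLQ19}.
\end{rem}

\subsection{Overview of the main ideas}

We describe the complex case. The Real case is proved at the same time.

\subsubsection{Reduction to one map}
It is enough to extend the unit of $\BP{n}^{tC_p}$ over $\BP{n-1}$ (Proposition \ref{prop:criterion}). Since $\BP{n-1}$ is a regular quotient of $MU$, the obstructions lie in the cohomology of a Koszul complex. These groups are not zero, and degree arguments cannot help because the target is $2$-periodic.

\subsubsection{The Frobenius and the weight filtration}
We replace degree by a \emph{weight}, for which $v_i$ has weight $p^i$ and the periodicity class $x$ has weight zero. We map $MU$ to the Tate construction by the Tate-valued Frobenius $\varphi$ instead of the canonical map. The class $\varphi(v_j)$ has weight at least $p^{j+1}$, and this confines the obstructions to large weights. Power operations were used for height-lowering results about Lubin--Tate theory by Hahn \cite{Hah16}, and the Frobenius has recently been used in this way by Huang \cite{Hua26}.

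\subsubsection{A vanishing line}
The obstruction groups vanish in large weights (Theorem \ref{thm:vanishing}). The relevant complex is the one that computes the Adams $E_2$-term for self-maps of $\BP{n-1}$. It was studied by Adams and Priddy \cite{AP76} at height one, and by Angeltveit and Lind \cite{AL17} and Lee \cite{Lee24} in general. We need a vanishing line of a specific slope, and we need it at the prime $2$, where the existence of any such line was left open in \cite{Lee24}. We obtain it by factoring the generic additive polynomial into polynomials of degree $p$. Together with Hochster's direct summand theorem, this reduces the problem to height one.

\subsection{Future work}
Two natural problems are not solved here. First, Theorem \ref{thmB} determines $(\BPR{n}^{C_2})^{t\Sigma_2}$ only up to Eilenberg--Mac Lane spectra. By Theorem \ref{thmD}, its exact homotopy type cannot be found by simply repeating Theorem \ref{thmA} for the ordinary Tate construction. Second, we do not describe the unlocalized periodic spectrum $ER(n)^{t\Sigma_2}$, because the Tate construction does not commute with inverting $v_n$.

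\subsection{Organization}
Section \ref{sec:real} collects background. Section \ref{sec:koszul} is purely algebraic and proves the vanishing line. In Section \ref{sec:weight} we construct the weight filtration and compute the leading terms of the Frobenius. Theorems \ref{thmA}, \ref{thmB}, and \ref{thmC} are proved in Section \ref{sec:blueshift}, and Theorem \ref{thmD} in Section \ref{sec:failure}.

\subsection{Notation}
We work in two settings at once.
\begin{enumerate}
\item[(C)] The prime $p$ is arbitrary, $\cS$ is the $\infty$-category of $p$-local spectra, $\rho=2$, $M=MU_{(p)}$, $H=H\F_p$, and $Z^t=Z^{tC_p}$.
\item[(R)] The prime is $2$, $\cS$ is the $\infty$-category of $2$-local genuine $C_2$-spectra, $\rho=1+\sigma$, $M=\MR_{(2)}$ is Real bordism, $H=H\underline{\F}_2$, and $Z^t=Z^{t_{C_2}\Sigma_2}$.
\end{enumerate}
Tate constructions are taken with respect to trivial actions. A \emph{ring} in $\cS$ is an $E_\infty$-algebra. We write $Z_d=\pi_{d\rho}Z$, meaning the $C_2$-equivariant group in setting (R), and call $d$ the \emph{degree}. So $v_i$ has degree $p^i-1$, and we omit the customary bars on Real classes. All power series are homogeneous.

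\section{Real oriented spectra and Tate constructions}\label{sec:real}

In this section we fix conventions and state the standard results that we use.

\subsection{Strongly even spectra}
In setting (C), we call $Z$ \emph{strongly even} if its odd homotopy groups vanish. In setting (R), we require that the Mackey functors $\underline{\pi}_{d\rho-1}Z$ vanish and that the restrictions $Z_d\to\pi^e_{2d}Z$ are bijective \cite[Definition 3.1]{HM17}. Equivalently, $\pi^{C_2}_{d\rho-i}Z=0$ for all $d$ and $i=1,2,3$ \cite[Lemma 1.2]{Gre18}.

Strongly even objects are closed under wedges, products, filtered colimits, cofibers of maps that are injective on $Z_*$, and limits of towers that are surjective on $Z_*$. The functor $Z\mapsto Z_*$ commutes with each of these operations. A map of strongly even objects that is bijective on $Z_*$ is an equivalence \cite[Lemma 3.4]{HM17}. We use these facts without comment.

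Let $\uH\colon D(\Z_{(p)})\to\cS$ be the Eilenberg--Mac Lane functor. In setting (R) it is $C\mapsto H\underline{\Z}\wedge_{H\Z}C$, whose underlying and fixed point spectra are both $C$. It preserves limits and colimits, and sends a group to its constant Mackey functor.

For $Z\in\cS$, put
\[
Z^{\geq d}=\Sigma^{d\rho}\tau_{\geq0}\Sigma^{-d\rho}Z,\qquad Z^{[c,d]}=Z^{\geq c}/Z^{\geq d+1}.
\]
This is the Postnikov or slice filtration at double speed. It is a lax symmetric monoidal functor to filtered objects, and $Z^{\geq d}$ is $d$-connective for $d\geq0$. If $Z$ is strongly even, then $Z^{\geq d}$ is strongly even with coefficients $Z_{*\geq d}$, and
\begin{equation}\label{eq:slice}
Z^{[d,d]}\simeq\Sigma^{d\rho}\uH(Z_d);
\end{equation}
see \cite[Section 2.4]{HM17}. After desuspension both sides lie in the heart of $\cS$, so \eqref{eq:slice} is natural in diagrams of strongly even objects.

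\subsection{Truncated Brown--Peterson spectra}
The objects $M$ and $M\wedge M$ are strongly even, and $(M_*,(M\wedge M)_*)$ is the $p$-local Hopf algebroid of formal group laws \cite{HK01}. Let $F$ be the universal law, and write $[p]_F(y)=\sum_{r\geq1}a_ry^r$. We have $(M\wedge M)_*=M_*[b_1,b_2,\dots]$, where $b(y)=\sum_{k\geq0}b_ky^{k+1}$ is the strict isomorphism from $\eta_RF$ to $F$. Let
\[
h\colon M_*\to\F_p[b_1,b_2,\dots]
\]
be the reduction of $\eta_R$ modulo the maximal homogeneous ideal of $M_*$. This is the mod $p$ Hurewicz map, and its kernel is generated by the $a_{p^j}$, $j\geq 0$.

Fix polynomial generators $u_k\in M_k$ such that the classes $v_j:=u_{p^j-1}$ lie in the kernel of $h$, and put $v_0=p$. After rescaling by units we have $(v_0,\dots,v_j)=(a_1,a_p,\dots,a_{p^j})$ and
\begin{equation}\label{eq:invariance}
a_{p^j}\equiv v_j\equiv\eta_R(v_j)\pmod{(v_0,\dots,v_{j-1})}.
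\end{equation}
If $k+1$ is not a power of $p$, then $h(u_k)$ is a nonzero multiple of $b_k$ modulo decomposables. See \cite[Section 3.1 and Appendix A2]{Rav86}. The Araki and Hazewinkel generators are possible choices for the $v_j$.

Let $M\langle n\rangle$ be the smash product over $M$ of the modules $M/u_k$ with $k\notin\{p-1,\dots,p^n-1\}$. This is $\BP{n}$ in setting (C) and $\BPR{n}$ in setting (R). Our results hold for every such choice of generators. In setting (R), we write $\EE(n)=v_n^{-1}M\langle n\rangle$ and $ER(n)=\EE(n)^{C_2}$.

For the rest of the paper we fix $n\geq1$ and put
\[
E=M\langle n\rangle,\quad B=M\langle n-1\rangle,\quad X=E^t,\quad T=M^t,\quad Q=(M\wedge M)^t,
\]
and $I=(v_0,\dots,v_{n-1})$.

\subsection{The parametrized Tate construction}
Let $\cF$ be the family of subgroups of $\Sigma_2\times C_2$ that meet $\Sigma_2$ trivially. For a $C_2$-spectrum $Z$, inflated to $\Sigma_2\times C_2$, one defines
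\[
Z^{t_{C_2}\Sigma_2}=\bigl(\widetilde{E\cF}\wedge F(E\cF_+,Z)\bigr)^{\Sigma_2}=\Phi^{\Sigma_2}F(E\cF_+,Z);
\]
see \cite{GM95,QS21} and \cite[Section 4]{LLQ19}. Replacing $E\cF$ by $E\Sigma_2$ in the first expression gives the ordinary Tate construction $Z^{t\Sigma_2}$. The latter commutes with $C_2$-fixed points and with representation suspensions.

In both settings, $Z\mapsto Z^t$ is exact and lax symmetric monoidal. The next lemma is the module form of \cite[Lemma 2.1]{AMS98} and of its Real analog in \cite{LLQ19}.

\begin{lem}\label{lem:tate}
Let $Z$ be a strongly even $M$-module such that $[p](x)$ acts injectively on $Z_*[[x]]$. Then $Z^t$ is strongly even and $Z^t_*=Z_*((x))/[p](x)$, where $x$ has degree $-1$.
\end{lem}

\begin{proof}
The classifying space $BC_p$, or $E\cF/\Sigma_2$ in setting (R), is the circle bundle of the $p$-th power of the tautological line bundle on $\mathbb{CP}^\infty$. Its $Z$-valued cochains are therefore the cofiber of $[p](x)$ acting on $F(\mathbb{CP}^\infty_+,Z)\simeq\prod_{k\geq0}\Sigma^{-k\rho}Z$. By the Thom isomorphism, $Z^t$ is obtained from this cofiber by inverting $x$.
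\end{proof}

\subsection{The Frobenius}
In setting (C), let $\varphi\colon M\to T$ be the Tate-valued Frobenius \cite[Section IV.1]{NS18}. It is a map of rings. Its effect on coefficients is given by the total power operation; see \cite{Qui71} and \cite[Section 2.3]{CL25}. With $\chi=\prod_{i=1}^{p-1}[i](x)$, we need two facts.
\begin{enumerate}
\item[(F1)] If $c\in M_d$, then $\varphi(c)=\chi^d\bigl(c^p+\sum_{i\geq1}c_ix^i\bigr)$ for some $c_i\in M_{pd+i}$.
\item[(F2)] The series $\chi^{-1}\prod_{i=0}^{p-1}(y+_F[i](x))$ is a strict isomorphism $F\to\varphi_*F$.
\end{enumerate}

In setting (R), model $\MR$ by a commutative orthogonal $C_2$-ring spectrum \cite[Appendix B]{HHR16}, and let $\Sigma_2$ act trivially on it. Multiplication is then a map of commutative $(\Sigma_2\times C_2)$-rings $N_{C_2}^{\Sigma_2\times C_2}\MR\to\MR$. Every subgroup in $\cF$ injects into $C_2$, so the target is $\cF$-equivalent to the inflation of $\MR$. Using the diagonal map of the norm \cite[Section 2]{ABGHLM18}, we obtain ring maps
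\[
\MR\longrightarrow\Phi^{\Sigma_2}N_{C_2}^{\Sigma_2\times C_2}\MR\longrightarrow\Phi^{\Sigma_2}F(E\cF_+,\MR).
\]
Localizing at $2$ gives $\varphi\colon M\to T$. Its underlying map is the Frobenius of $MU_{(2)}$. Since $M$ and $T$ are strongly even, (F1) and (F2) hold in this setting too.

\section{A vanishing line for Koszul cohomology}\label{sec:koszul}

In this section we prove the estimate that controls our obstruction groups.

\subsection{The complexes}
Fix $m\geq0$ and let $A=\F_p[w_0,\dots,w_m]$. Let $K_m$ be the Koszul complex over $A[t_1,t_2,\dots]$ with exterior generators $\tau_j$, $j>m$, and
\[
d\tau_j=f_j:=\sum_{i=0}^m w_i\,t_{j-i}^{p^i}.
\]
The differential preserves the following two gradings.
\[
\begin{array}{l|ccc}
 & w_i & t_k & \tau_j\\ \hline
\text{weight} & p^i & p^k-1 & p^j\\
\text{mass} & 0 & p^k & p^j
\end{array}
\]
Up to a factor of $2$, mass is the Mahowald weight used in \cite{AL17,Lee24}. The summand $K_m[\mu]$ of mass $\mu$ is a finite complex of finitely generated free $A$-modules. Put $D_m[\mu]=\Hom_A(K_m[\mu],A)$. A cochain has weight $e$ if it raises weights by $e$.

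\begin{thm}\label{thm:vanishing}
For all $m,\mu\geq0$ and $s\geq1$, the group $H^s(D_m[\mu])$ is concentrated in weights at most $1-3s$.
\end{thm}

We refine the weight to a bigrading. Give the cochain $w_0^{c_0}\cdots w_m^{c_m}(\tau_Jt_1^{e_1}t_2^{e_2}\cdots)^\vee$ the bidegree
\[
(\ell,r)=\Bigl(\sum c_i-\#J,\ \sum c_ip^i+\sum e_k\Bigr).
\]
The differential preserves the bidegree, and the weight is $r-\mu$.

We will use the following observation twice.
\begin{itemize}
\item[($*$)] Set all the variables $w_0,\dots,w_m$ except $w_i$ equal to zero. The differential becomes $w_i$ times the Koszul differential of the regular sequence $(t_{j-i}^{p^i})_{j>m}$. Hence, in positive degrees, the cohomology of the resulting quotient of $D_m[\mu]$ is spanned by cocycles with constant coefficients.
\end{itemize}

\subsection{Height one}
For $m=1$ the cohomology was computed in \cite{AP76}. We only need two inequalities, which we prove directly.

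\begin{lem}\label{lem:one}
A nonzero class of bidegree $(\ell,r)$ in $H^0(D_1[\mu])$ satisfies $r\leq p\ell+\mu$. A nonzero class in $H^1(D_1[\mu])$ satisfies $r\leq\mu-2p$.
\end{lem}

\begin{proof}
The first inequality holds for every basis cochain with $J=\emptyset$.

Let $P=H^1(D_1[\mu])$. A $1$-cochain with constant coefficients has bidegree $(-1,e)$ with $0\leq e\leq\mu/p-p$. For $i=0,1$, the group $P/w_iP$ embeds in $H^1(D_1[\mu]/w_i)$, so by ($*$) it lies in these bidegrees. Since $P$ is bounded below in $\ell$, it is generated in these bidegrees as an $\F_p[w_0]$-module, and also as an $\F_p[w_1]$-module. The bidegree of a nonzero class can therefore be written in two ways:
\[
(\ell,r)=(c-1,\,e+c)=(c'-1,\,e'+pc'),\qquad 0\leq e,e'\leq\mu/p-p .
\]
Then $c=c'$ and $(p-1)c=e-e'\leq e$. Hence $r\leq 2e\leq\mu-2p$.
\end{proof}

\subsection{Factoring additive polynomials}
Let $m\geq1$ and $\widetilde A=\F_p[\alpha_1,\beta_1,\dots,\alpha_m,\beta_m]$. Put $L_i(y)=\alpha_iy+\beta_iy^p$, and define a ring map $A\to\widetilde A$ by
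\[
\sum_{i=0}^m w_iy^{p^i}=L_1\circ L_2\circ\cdots\circ L_m(y).
\]
Grade $\widetilde A$ by the free abelian group on $\epsilon_0,\dots,\epsilon_m$, giving $\alpha_i$ multidegree $\epsilon_{i-1}-\epsilon_i$ and $\beta_i$ multidegree $\epsilon_{i-1}-p\epsilon_i$. Then $w_i$ has multidegree $\epsilon_0-p^i\epsilon_m$.

\begin{lem}\label{lem:split}
The map $A\to\widetilde A$ is a split injection of $A$-modules.
\end{lem}

\begin{proof}
Consider an additive polynomial $\sum w_iy^{p^i}$ over $\overline{\F}_p$ with $w_0w_m\neq0$. A full flag in its space of roots factors it into $m$ additive polynomials of degree $p$. So the map on spectra has dense image, and $A\to\widetilde A$ is injective.

Let $A'\subseteq\widetilde A$ be spanned by the monomials with multidegree in $\Z\epsilon_0+\Z\epsilon_m$. This is a finitely generated algebra containing $A$, and it is an $A'$-module summand of $\widetilde A$. A monomial $\prod\alpha_i^{c_i}\beta_i^{d_i}$ lies in $A'$ exactly when $c_i+pd_i=c_{i+1}+d_{i+1}$ for $1\leq i<m$. If such a monomial is not constant, it involves $\alpha_i$ or $\beta_i$ for every $i$.

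At a geometric point where all the $w_i$ vanish, some $L_i$ is zero. Every nonconstant monomial of $A'$ is therefore nilpotent in $\widetilde A/(w_0,\dots,w_m)$, and hence in its subring $A'/(w_0,\dots,w_m)$. So the latter is finite-dimensional. The coefficient of $\epsilon_0$ is a connected grading on $A'$, so $A'$ is finite over $A$ by Nakayama's lemma.

Hochster's theorem \cite{Hoc73} states that a regular Noetherian ring containing a field is a module summand of every module-finite extension ring. Thus $A$ is a summand of $A'$, and so of $\widetilde A$.
\end{proof}

\begin{prop}\label{prop:H1}
For $m\geq1$, the group $H^1(D_m[\mu])$ is concentrated in weights at most $-2p$.
\end{prop}

\begin{proof}
Introduce variables $t^{(i)}_k$ for $1\leq i\leq m$ and $k\geq m-i+1$, and set $t^{(0)}_k=0$. Let $\widetilde K$ be the Koszul complex over $\widetilde A[t^{(i)}_k]$ with
\begin{equation}\label{eq:extended}
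d\tau^{(i)}_k=\alpha_it^{(i)}_k+\beta_i\bigl(t^{(i)}_{k-1}\bigr)^p-t^{(i-1)}_k,\qquad 1\leq i\leq m,\quad k\geq m-i+2 .
\end{equation}
Give $t_k^{(i)}$ multidegree $\epsilon_i$ and $\tau_k^{(i)}$ multidegree $\epsilon_{i-1}$, and give both mass $p^k$.

The relations with $i\geq2$, together with the variables $t_k:=t^{(m)}_k$, are polynomial generators of $\widetilde A[t^{(i)}_k]$. Killing these relations identifies $t^{(i)}_k$ with the coefficient of $y^{p^k}$ in $L_{i+1}\circ\cdots\circ L_m(\sum_l t_ly^{p^l})$. The relations with $i=1$ then become the $f_k$. We obtain a quasi-isomorphism $\widetilde K[\mu]\to\widetilde A\otimes_AK_m[\mu]$ of finite free complexes.

Suppose that $H^1(D_m[\mu])$ is nonzero in bidegree $(\ell,r)$. By Lemma \ref{lem:split}, the $\widetilde A$-dual of $\widetilde K[\mu]$ has nonzero $H^1$ in multidegree $\ell\epsilon_0-r\epsilon_m$.

Filter $\widetilde K[\mu]$ by placing $t^{(i)}_k$ and $\tau^{(i)}_k$ in level $ip^k$. This finite filtration removes the last term of \eqref{eq:extended}. So the associated graded of $\widetilde K$ is a tensor product over $\F_p$ of $m$ copies of $K_1$. The $i$-th copy has coefficients $\alpha_i,\beta_i$, and its masses are multiplied by $p^{m-i}$. A cochain of bidegree $(\ell_i,r_i)$ on this copy has multidegree $\ell_i\epsilon_{i-1}-r_i\epsilon_i$.

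By the K\"unneth formula, there are nonzero cohomology classes of complexes $D_1[\mu_i]$, $1\leq i\leq m$, whose bidegrees $(\ell_i,r_i)$ satisfy
\[
\mu=\sum_i p^{m-i}\mu_i,\qquad \ell_{i+1}=r_i\quad(1\leq i<m),\qquad r_m=r .
\]
One of these classes, say the $q$-th, lies in $H^1$, and the others lie in $H^0$. Lemma \ref{lem:one} gives $r_q\leq\mu_q-2p$, and $r_i\leq pr_{i-1}+\mu_i$ for $i>q$. Hence
\[
r\leq p^{m-q}(\mu_q-2p)+\sum_{i>q}p^{m-i}\mu_i\leq\mu-2p.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
We use induction on $m$. If $m=0$, then by ($*$) the group $H^s$ lies in weights at most $-(p+\dots+p^s)\leq1-3s$. For $m\geq1$ and $s=1$ we apply Proposition \ref{prop:H1}. Now let $m\geq 1$ and $s\geq2$, and write $D=D_m[\mu]$.

Modulo $w_0$, the $f_j$ are the defining relations of $K_{m-1}$ in the variables $w_1,\dots,w_m$ and $t_k^p$. Thus $K_m/w_0$ is a sum of copies of $K_{m-1}$ with weights multiplied by $p$. The copies are indexed by the monomials in the $t_k$ with exponents less than $p$, and these monomials have nonnegative weight. By induction, $H^{s-1}(D/w_0)$ lies in weights at most $p(4-3s)\leq 8-6s$. The long exact sequence shows that the kernel of $w_0$ on $H^s(D)$ lies in weights at most $7-6s\leq1-3s$.

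After inverting $w_0$, the $f_j$ together with $t_1,\dots,t_m$ are polynomial generators. So $K_m[w_0^{-1}]$ resolves a free $A[w_0^{-1}]$-module, and $H^s(D)$ is $w_0$-power torsion. Every nonzero class therefore has a nonzero $w_0$-power multiple in the kernel of $w_0$. Since $w_0$ has positive weight, the bound follows.
\end{proof}

\begin{rem}
The cohomology of $\bigoplus_\mu D_m[\mu]$ is the Adams $E_2$-term for self-maps of $\BP{m}^\wedge_p$ \cite[Sections 2 and 3]{Lee24}. A class in $H^s$ of weight $e$ and polynomial degree $f$ has Adams filtration $f$ and stem $2e+s-2f$. By Theorem \ref{thm:vanishing}, an odd stem is at most $-3-2f$, so the $(-1)$-stem is zero. As explained in \cite[Section 1.3]{Lee24}, it follows that a $p$-local spectrum of finite type with the mod $p$ cohomology of $\BP{m}$, as a Steenrod module, has $p$-completion $\BP{m}^\wedge_p$. Lee records this as open for $p=2$ and $m\geq4$, because of a gap in \cite{AL17}.
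\end{rem}

\section{The weight filtration and the Frobenius}\label{sec:weight}

In this section we show that the Koszul complex of the Frobenius images of the $u_k$ is governed by $K_{n-1}$.

\subsection{Weights}
On $M_*$ and $M_*[b]=M_*[b_1,b_2,\dots]$, define weight to be degree. On $E_*=\Z_{(p)}[v_1,\dots,v_n]$ and $E_*[b]$, give $b_k$ weight $k$ and give $v_i$ weight $p^i$, which is one more than its degree.

Let $V$ be one of these four rings, and let $\Fil^wV$ be the span of the monomials of weight at least $w$. The series $[p](x)$ is $px$ plus terms of positive weight. Hence the groups $(\Fil^wV)((x))/[p](x)$ form a complete filtration of $V((x))/[p](x)$ by ideals, with associated graded $(V/p)[x^{\pm1}]$. This filters the rings $T_*$, $Q_*$, $X_*$, and
\[
\Gamma:=E_*[b]((x))/[p](x).
\]
The maps $T_*\to X_*$ and $Q_*\to\Gamma$ preserve the filtrations. The relation $[p](x)=0$ shows that $p\in\Fil^1T_*$ and $p\in\Fil^pX_*$.

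We now realize these filtrations in $\cS$. A filtered object $Z^\bullet$ is a tower $\cdots\to Z^{w+1}\to Z^w\to\cdots$. Its underlying object is the colimit, and it is \emph{complete} if the limit is zero. We write $Z^\bullet(a)$ for the shift $Z^{\bullet-a}$.

\begin{lem}\label{lem:filtration}
There is a module $E^\bullet$ over the filtered ring $M^{\geq\bullet}$, with underlying module $E$, such that each $E^w$ is strongly even and $E^w_*=\Fil^wE_*$.
\end{lem}

\begin{proof}
Call $\bigoplus_wZ^w_*$ the coefficients of $Z^\bullet$, and let $\nu$ denote the structure map, of weight $-1$. The coefficients of $M^{\geq\bullet}$ are $M_*[\nu]$, with $u_k$ in weight $k$. Coning off the generators that define $E$ gives a filtered module with underlying module $E$ and coefficients $E_*[\nu]$.

For $i=1,\dots,n$ in turn, replace the current module $Z^\bullet$ by the cofiber of $\nu\tilde v_i-v_i$ acting on
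\[
Z^\bullet[\tilde v_i]=\bigvee_{r\geq0}\Sigma^{r(p^i-1)\rho}Z^\bullet(rp^i),
\]
where $\tilde v_i$ shifts the summands. The map $\nu$ is the identity on underlying objects, so the underlying module does not change. At each step $\nu$ is injective on coefficients, and therefore so is $\nu\tilde v_i-v_i$. The result is levelwise strongly even with coefficients $\Z_{(p)}[\nu,\tilde v_1,\dots,\tilde v_n]$, as required.
\end{proof}

Apply $(-)^t$ levelwise to $M^{\geq\bullet}$, $(M\wedge M)^{\geq\bullet}$, and $E^\bullet$. We obtain a filtered ring $T^\bullet$, a $T^\bullet$-algebra $Q^\bullet$ (by the left unit), and a $T^\bullet$-module $X^\bullet$. By Lemma \ref{lem:tate}, they are levelwise strongly even and complete, and they realize the filtrations of $T_*$, $Q_*$, and $X_*$. For $e\in\Z$, define
\[
N^e=\Hom_{T^\bullet}\bigl(Q^\bullet(e),X^\bullet\bigr)\in\cS .
\]

\begin{lem}\label{lem:N}
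The object $N^e$ is strongly even, and $N^e_*$ is the group of $X_*$-linear maps $\Gamma\to X_*$ that raise filtration by at least $e$. An element of $Q_*$ acts by precomposition with multiplication by its image in $\Gamma$.
\end{lem}

\begin{proof}
The module $(M\wedge M)^{\geq\bullet}$ is free over $M^{\geq\bullet}$ on the monomials $b^R$, of degree and weight $|R|$. Only finitely many monomials contribute to each graded piece. Therefore $\bigvee_R\Sigma^{|R|\rho}T^\bullet(|R|)\to Q^\bullet$ is an equivalence on associated graded objects. Since $X^\bullet$ is complete, $N^e\simeq\prod_R\Sigma^{-|R|\rho}X^{e+|R|}$.

A map $\Gamma\to X_*$ as in the statement is likewise given by arbitrary values in $\Fil^{e+|R|}X_*$ on the $b^R$. Its composite with $Q_*\to\Gamma$ is the map induced by the corresponding element of $N^e_*$, because both are continuous, $T_*$-linear, and agree on the $b^R$.
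\end{proof}

\subsection{Leading terms of the Frobenius}
Let $g\colon M\to Q$ be the ring map $(\eta_R)^t\circ\varphi$. Let $S$ be the set of positive integers other than $p-1,\dots,p^{n-1}-1$, so that $B=M/(u_k:k\in S)$. For $k\in S$, put $g_k=g(u_k)$ and
\[
\omega_k=\begin{cases}p(k+1)&\text{if $k+1$ is a power of $p$,}\\ pk&\text{otherwise.}\end{cases}
\]

The class $x$ is a unit of degree $-1$ and weight $0$. So we lose nothing by setting $x=1$ in associated graded rings, and we do this from now on. Then $\gr X_*$ becomes $A=\F_p[v_1,\dots,v_n]$ and $\gr\Gamma$ becomes $A[b]$. Define
\[
w_0=v_1,\qquad w_i=v_{i+1}-v_i^p\quad(0<i<n),\qquad w_n=-v_n^p,\qquad t_l=b_{p^l-1}^{\,p},
\]
so that $t_0=1$. Then $A=\F_p[w_0,\dots,w_{n-1}]$ and $w_n\in(w_0,\dots,w_{n-1})^2$. The weights of $w_i$ and $t_l$ are $p$ times those of Section \ref{sec:koszul}.

\begin{prop}\label{prop:leading}
For $k\in S$, the class $g_k$ lies in $\Fil^{pk}Q_*$, and its image in $\Gamma$ lies in $\Fil^{\omega_k}\Gamma$. Let $\bar g_k$ be its class in $\gr^{\omega_k}\Gamma$.
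\begin{enumerate}
\item If $k+1$ is not a power of $p$, then $\bar g_k=\pm h(u_k)^p$.
\item If $k=p^j-1$, then $\bar g_k\equiv-\sum_{i=0}^nw_it_{j-i}^{p^i}$ modulo the classes in \textup{(1)}.
\end{enumerate}
\end{prop}

\begin{proof}
Let $F'=\eta_RF$, and let $x'=b^{-1}(x)$ be the image of $x$ under $(\eta_R)^t$. Modulo $\Fil^1$, we have $p=0$ and $x'=x$, the law $F'$ is additive, and the image $\chi'$ of $\chi$ is $-x^{p-1}$.

Let $c\in M_d$. By (F1), $g(c)$ lies in $\Fil^{pd}Q_*$ with leading term $\pm\eta_R(c)^p$. In $E_*[b]$, a monomial of degree $pd$ that involves some $v_i$ has weight greater than $pd$. Hence
\begin{equation}\label{eq:crude}
\text{the class of $g(c)$ in $\gr^{pd}\Gamma$ is $\pm h(c)^p$.}
\end{equation}
This proves the first assertion and (1).

For (2) we use the $p$-series. Give $y$ weight $-1$; that is, say that $\sum\gamma_ry^r\in\Gamma[[y]]$ lies in $\Fil^w$ if $\gamma_r\in\Fil^{w+r}\Gamma$ for all $r$. Let
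\[
\theta(y)=(\chi')^{-1}\prod_{i=0}^{p-1}\bigl(y+_{F'}[i]_{F'}(x')\bigr).
\]
By (F2), $\theta$ is an isomorphism $F'\to g_*F$, and so
\begin{equation}\label{eq:pseries}
\sum_{r\geq1}g(a_r)\,\theta(y)^r=\theta\bigl([p]_{F'}(y)\bigr).
\end{equation}

We first compute the right side. We have $a_1=p\in\Fil^2\Gamma$. A monomial in $E_*$ of degree $r-1$ with $q$ factors has weight $r-1+q$. Together with \eqref{eq:invariance}, this shows that $[p]_F(y)$ lies in $\Fil^0$ and is congruent to $\sum_{i=1}^nv_iy^{p^i}$ modulo $\Fil^1$. Next, $b(y)\in\Fil^{-1}$. If $z\in\Fil^0$ has no constant term, then $b^{-1}(z)\equiv z$ and $\theta(z)\equiv z-z^p/x^{p-1}$ modulo $\Fil^1$. Since $[p]_{F'}(y)=b^{-1}([p]_F(b(y)))$, the right side of \eqref{eq:pseries} lies in $\Fil^0$, and its class in $\gr^0$ is
\begin{equation}\label{eq:right}
\sum_{i=1}^nv_i\,b(y)^{p^i}-\Bigl(\sum_{i=1}^nv_i\,b(y)^{p^i}\Bigr)^p=\sum_{i=0}^nw_i\,b(y)^{p^{i+1}}.
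\end{equation}

We turn to the left side. The coefficient of $y^rz^s$ in $F'(y,z)$ has weight at least $r+s-1$. Each factor $y+_{F'}[i]_{F'}(x')$ is therefore congruent to $y$ modulo $\Fil^0$, and $\theta(y)$ lies in $\Fil^{-p}$ with leading term $-y^p$. Let $\delta$ be the largest integer such that $g(a_r)\in\Fil^{pr+\delta}\Gamma$ for all $r$. It exists because $g(a_r)\in\Fil^{p(r-1)}\Gamma$ and $g(a_1)=p\neq0$. The left side of \eqref{eq:pseries} lies in $\Fil^\delta$, and its class $\sum_r\overline{g(a_r)}(-y^p)^r$ in $\gr^\delta$ is nonzero. Comparison with the right side gives $\delta\geq0$.

Thus $g(a_{p^j})\in\Fil^{p^{j+1}}\Gamma$ for all $j\geq0$. For $j\geq n$, the coefficient of $y^{p^{j+1}}$ in \eqref{eq:right} shows that its class is $-\sum_{i=0}^nw_it_{j-i}^{p^i}$.

Finally, write $v_j=a_{p^j}+\sum_{i<j}c_ia_{p^i}$, with $c_i$ of degree $p^j-p^i$. By \eqref{eq:crude}, each $g(c_ia_{p^i})$ lies in $\Fil^{p^{j+1}}\Gamma$, and its class is a multiple of $h(c_i)^p$. Since $c_i$ has positive degree, $h(c_i)^p$ lies in the ideal generated by the classes in (1).
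\end{proof}

\subsection{The obstruction groups}
For a finite subset $J\subset S$, put $\|J\|=\sum_{k\in J}k$ and $\omega_J=\sum_{k\in J}\omega_k$. By Lemma \ref{lem:N} and Proposition \ref{prop:leading}, the operator $\psi\mapsto\psi(g_k\cdot-)$ carries $N^e_*$ into $N^{e+\omega_k}_{*+k}$. These operators commute, so they define a Koszul cochain complex $C(e)$ of graded groups, with
\[
C^s(e)_d=\prod_{J\subset S,\ \#J=s}N^{e+\omega_J}_{d+\|J\|}.
\]
We have inclusions $C(e+1)\subset C(e)$, and $C(e)$ is complete for the resulting filtration.

\begin{prop}\label{prop:obstruction}
If $s\geq1$ and $e>p(1-3s)$, then $H^s(C(e))=0$. Moreover, there is a cocycle $\psi\in C^0(0)_0$ with $\psi(1)=1$.
\end{prop}

\begin{proof}
Let $C'(e)\subset C(e)$ be the subcomplex obtained by requiring $0$-cochains to vanish on $1\in\Gamma$. We claim that $H^s(C'(e))=0$ in the stated range. This implies the first assertion. For the second, let $\psi_0\in C^0(0)_0$ send $1$ to $1$ and the other monomials $b^R$ to zero. The claim gives $\psi_1\in C'^0(0)_0$ with $d\psi_1=d\psi_0$, and we take $\psi=\psi_0-\psi_1$.

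By completeness, it suffices to prove the claim for the quotients $C'(e)/C'(e+1)$. Let $\bar K$ be the Koszul complex of the $\bar g_k$ over $A[b]$, with its $k$-th generator in weight $\omega_k$. In each degree $d$, the quotient is the complex of $A$-linear maps $\bar K/A\to A$ of weight $e$.

The ring $\F_p[b]$ is polynomial on the $b_{p^l-1}$ and the $h(u_k)$ with $k+1$ not a power of $p$. So the classes in Proposition \ref{prop:leading}(1) form a regular sequence. The quotient by them is $\F_p[t_1,t_2,\dots]\otimes V$, where $V$ is spanned by the monomials in these generators with exponents less than $p$. We get a quasi-isomorphism $\bar K\to K'\otimes V$, where $K'$ is the Koszul complex over $A[t_1,t_2,\dots]$ of the elements
\[
f_j+w_nt_{j-n}^{p^n},\qquad j\geq n.
\]
Here the $f_j$ are the relations of $K_{n-1}$. The induced map $\bar K/A\to(K'\otimes V)/A$ is a quasi-isomorphism of bounded below complexes of free graded $A$-modules, so it is a homotopy equivalence.

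Suppose first that the terms involving $w_n$ are omitted. The dual of $(K'\otimes V)/A$ is then a product of complexes $D_{n-1}[\mu]$, whose weights have been multiplied by $p$ and then lowered by the weight of a monomial of $V$. By Theorem \ref{thm:vanishing}, its $H^s$ vanishes in weights greater than $p(1-3s)$.

Now restore these terms. The differential of $D_{n-1}[\mu]$ raises polynomial degree in $w_0,\dots,w_{n-1}$ by exactly one, and the extra terms raise it by at least two. So the part of lowest polynomial degree of an $s$-cocycle is a cocycle for the simpler differential, and we can remove it by subtracting a coboundary. Repeating this process converges, since the value of a cochain of weight $e$ on a given basis element has bounded polynomial degree.
\end{proof}

\section{Integral blueshift}\label{sec:blueshift}

We first extend the unit of $X$ over $B$. We then deduce the splittings.

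\subsection{Extending the unit}

\begin{prop}\label{prop:unit}
There is a map $B\to X$ in $\cS$ that sends $1$ to $1$.
\end{prop}

\begin{proof}
Regard $Q$ as an $M$-algebra through $g$, and let $Y=Q\wedge_MB=Q/(g_k:k\in S)$. There is a unital map $B\to Y$. So it suffices to construct a $T$-linear map $Y\to X$ that sends $1$ to $1$.

\emph{Step 1: a filtered cube.}
Let $V$ be a functor on the poset of finite subsets of $S$. Write $\Tot V$ for the limit of the total fibers of its restrictions to the subsets of $S'$, as $S'$ runs through the finite subsets of $S$. This construction commutes with limits. If $V$ takes values in abelian groups, then $\Tot V$ is the cochain complex with terms $\prod_{\#J=s}V(J)$.

Since $\omega_k-p\leq pk$, each $g_k$ lifts to a map $\Sigma^{k\rho}Q^\bullet(\omega_k-p)\to Q^\bullet$. Smash these maps together over $Q^\bullet$, shift by $e$, and map into $X^\bullet$. This gives a functor of $J$ and $e$,
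\[
N^e_J=\Sigma^{-\|J\|\rho}N^{e+\omega_J-p\,\#J},
\]
with strongly even values. Put $N^{-\infty}_J=\colim_{e\to-\infty}N^e_J$. Passing to underlying objects gives a map
\begin{equation}\label{eq:tot}
\Tot_J N^{-\infty}_J\longrightarrow\Hom_T(Y,X).
\end{equation}

Let $\cK(e)_d$ be the complex $\Tot_J(N^e_J)_d$. Its terms are $\cK^s(e)=C^s(e-ps)$, and its differential is the Koszul differential. By \eqref{eq:slice},
\begin{equation}\label{eq:layer}
\Tot_J(N^e_J)^{[d,d]}\simeq\Sigma^{d\rho}\uH\bigl(\cK(e)_d\bigr),
\end{equation}
naturally in $e$.

\emph{Step 2: lowering $e$ kills obstructions.}
Let $s\geq1$ and $e>p(1-2s)$. By Proposition \ref{prop:obstruction}, a cocycle in $\cK^s(e)=C^s(e-ps)$ is the coboundary of an element of $C^{s-1}(e-ps)=\cK^{s-1}(e-p)$. So $\cK(e)\to\cK(e-p)$ is zero on $H^s$.

Put $e_d=-2pd$. For $d\geq1$, it follows that both maps
\[
\cK(e_{d-1})\to\cK(e_{d-1}-p)\to\cK(e_d)
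\]
are zero on $H^s$ for all $s>d$. Over the hereditary ring $\Z_{(p)}$, a composite of two maps that vanish on cohomology is zero in the derived category. Hence the map of cohomological truncations $\tau^{>d}\cK(e_{d-1})\to\tau^{>d}\cK(e_d)$ is zero.

For any complex $\cK$, the object $\Sigma^{d\rho}\uH(\tau^{\leq d}\cK)$ is connective. Thus $\pi_{-1}\Sigma^{d\rho}\uH(\cK)$ injects into $\pi_{-1}\Sigma^{d\rho}\uH(\tau^{>d}\cK)$. By \eqref{eq:layer}, the map
\begin{equation}\label{eq:zero}
\pi_{-1}\Tot_J\bigl(N^{e_{d-1}}_J\bigr)^{[d,d]}\longrightarrow\pi_{-1}\Tot_J\bigl(N^{e_d}_J\bigr)^{[d,d]}
\end{equation}
is zero.

\emph{Step 3: climbing the tower.}
We construct classes $z_d\in\pi_0\Tot_J(N_J^{e_d})^{[0,d]}$. For $d=0$ this group is $H^0(\cK(0)_0)$, and we let $z_0$ be the cocycle $\psi$ of Proposition \ref{prop:obstruction}. The obstruction to lifting $z_{d-1}$ one stage lies in the source of \eqref{eq:zero}. So the image of $z_{d-1}$ in $\pi_0\Tot_J(N_J^{e_d})^{[0,d-1]}$ lifts to a class $z_d$.

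The images of the $z_d$ form a compatible sequence in the groups $\pi_0\Tot_J(N_J^{-\infty})^{[0,d]}$. For any $Z$ we have $Z^{\geq0}\simeq\lim_dZ^{[0,d]}$. By the Milnor sequence, our sequence comes from a class in $\pi_0\Tot_J(N_J^{-\infty})^{\geq0}$. Its component at $J=\emptyset$ is $\psi$, since $\pi_0Z^{\geq0}=\pi_0Z^{[0,0]}$. Under \eqref{eq:tot} it gives a map $Y\to X$ that sends $1$ to $\psi(1)=1$.
\end{proof}

\subsection{The splitting}
Let $\Pi=\prod_{k\in\Z}\Sigma^{k\rho}B^\wedge_p$. This object is strongly even. We denote the unit of its $k$-th factor by $x^{-k}$.

\begin{prop}\label{prop:criterion}
Every map $\iota\colon B\to X$ with $\iota(1)=1$ determines an equivalence $f\colon\Pi\to X$ with $f(x^{k})=x^{k}$.
\end{prop}

\begin{proof}
We use the completion of a module spectrum at a finitely generated ideal, which does not depend on the chosen generators \cite{GM95b}.

The $T$-module $X$ is $I$-complete. Indeed, $X\simeq\lim_wX/X^w$, and the generators of $I$ lie in $\Fil^1T_*$, so they act nilpotently on each $X/X^w$.

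The $M$-module $\Pi$ is the $I$-completion of $\bigvee_k\Sigma^{k\rho}B$. It is $I$-complete because $B^\wedge_p$ is $p$-complete and bounded below. Modulo $I$, the map from the wedge is $\bigvee_k\Sigma^{k\rho}H\to\prod_k\Sigma^{k\rho}H$. This is an equivalence, because the homotopy of $\Sigma^{k\rho}H$ lies between dimensions $k$ and $2k$.

By \eqref{eq:invariance}, the left and right images of $I$ generate the same ideal in the coefficients of $T\wedge M$. Let $W$ be the completion of the $(T\wedge M)$-module $T\wedge B$ at this ideal. The $T$-linear extension $T\wedge B\to X$ of $\iota$ factors through $W$. The powers of $x$ give a map $\bigvee_k\Sigma^{k\rho}B\to T\wedge B$ that is linear over the right copy of $M$, and it extends to $\Pi\to W$. Let $f$ be the composite $\Pi\to W\to X$.

It remains to show that $f$ is bijective on coefficients. Put $y_i=v_ix^{p^i-1}$. Then $\Pi_0=\Z_p[[y_1,\dots,y_{n-1}]]$, while $X_0$ is the quotient of $\Z_{(p)}[[y_1,\dots,y_n]]$ by
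\[
[p](x)/x\equiv p+y_1+\dots+y_n\pmod{(p,y_1,\dots,y_n)^2}.
\]
So $X_0$ is a complete regular local ring with regular parameters $p,y_1,\dots,y_{n-1}$; compare \cite[Section 2]{AMS98}. Thus $\Pi_*$ and $X_*$ are both $I$-adically complete, with associated graded $\F_p[x^{\pm1}][v_0,\dots,v_{n-1}]$.

List the monomials in $v_0,\dots,v_{n-1}$ as $m_0,m_1,\dots$, in order of increasing number of factors. Break ties so that replacing a factor $v_i$ by $v_l$ with $l<i$ gives a later monomial. Let $\mathfrak a_r=(m_r,m_{r+1},\dots)$. These ideals refine the $I$-adic filtration, and the $r$-th quotient of both $\Pi_*$ and $X_*$ is $\F_p[x^{\pm1}]\,m_r$. By \eqref{eq:invariance}, $\eta_R(m_r)\equiv m_r$ modulo $\mathfrak a_{r+1}$. The linearity of the two maps that make up $f$ now gives
\begin{equation}\label{eq:triangular}
f(\mathfrak a_r\Pi_*)\subseteq\mathfrak a_rX_*,\qquad f(m_rx^k)\equiv m_rx^k\pmod{\mathfrak a_{r+1}X_*}.
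\end{equation}
So $f$ is bijective on associated graded groups, and hence on coefficients. Both objects are strongly even, so $f$ is an equivalence.
\end{proof}

Propositions \ref{prop:unit} and \ref{prop:criterion} together give our main result. In setting (R) it is Theorem \ref{thmA}, and in setting (C) it is \eqref{eq:conj}.

\begin{thm}\label{thm:main}
In both settings, and for all $n\geq1$, there is an equivalence
\[
\prod_{k\in\Z}\Sigma^{k\rho}M\langle n-1\rangle^\wedge_p\simeq M\langle n\rangle^t
\]
that takes the unit of the $k$-th factor to $x^{-k}$.\qed
\end{thm}

\begin{thm}\label{thm:groups}
Let $G$ be a finite group with Sylow $p$-subgroup $C_p$, and let $d$ be the order of the image $U$ of $N_G(C_p)$ in $\operatorname{Aut}(C_p)=\F_p^\times$. Then
\[
\BP{n}^{tG}\simeq\prod_{k\in\Z}\Sigma^{2dk}\BP{n-1}^\wedge_p .
\]
\end{thm}

\begin{proof}
We work in setting (C). The index of $C_p$ is prime to $p$, so the composite $E^{tG}\to X\to E^{tG}$ of restriction and transfer is an equivalence. The Tate construction for the trivial group is zero. By the double coset formula, the other composite therefore acts on $X_*$ as a unit multiple of $\sum_{u\in U}u$. So restriction identifies $\pi_*E^{tG}$ with the invariants $X_*^U$.

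An element $u\in U$ fixes the $v_i$ and sends $x$ to $[u](x)$, which is $ux$ modulo $IX_*$. The invariants in $\mathfrak a_rX_*/\mathfrak a_{r+1}X_*$ are thus $\F_p[x^{\pm d}]\,m_r$. Restrict $f$ to the factors of $\Pi$ whose index is divisible by $d$, and compose with the transfer. By \eqref{eq:triangular}, the result is bijective on homotopy groups.
\end{proof}

\subsection{Fixed points and Real Johnson--Wilson theory}\label{ss:fixed}

\begin{proof}[Proof of Theorem \ref{thmB}]
We work in setting (R). The map $E\Sigma_2\to E\cF$ induces $M$-linear maps
\begin{equation}\label{eq:zigzag}
E^{t\Sigma_2}\longleftarrow\bigl(\widetilde{E\Sigma_2}\wedge F(E\cF_+,E)\bigr)^{\Sigma_2}\longrightarrow X,
\end{equation}
as in \cite[Section 4]{LLQ19}. Both are equivalences on underlying spectra. Hence $(E^{t\Sigma_2})^{hC_2}\simeq X^{hC_2}\simeq\Pi^{hC_2}$, by Theorem \ref{thm:main}.

For any $M$-module $Z$, the spectrum $\Phi^{C_2}Z$ is a module over $\Phi^{C_2}\MR\simeq MO$. It is therefore a wedge of suspensions of $H\F_2$. Apply this to the cofiber of $E^{t\Sigma_2}\to F(EC_{2+},E^{t\Sigma_2})$. Its underlying spectrum is zero, so its fixed points are its geometric fixed points. This proves (1).

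Now let $n\geq2$. The cofiber sequence $Z_{hC_2}\to Z^{C_2}\to\Phi^{C_2}Z$ shows that an $M$-linear map is a $K(n-1)$-equivalence on fixed points whenever it is one on underlying spectra. We claim that this applies to \eqref{eq:zigzag} and to the maps
\[
E^{t\Sigma_2}\to\EE(n)^{t\Sigma_2},\qquad
\Pi\longleftarrow\prod_k\Sigma^{k\rho}B\simeq\lim_i\bigvee_{j\geq-i}\Sigma^{j\rho}B\longrightarrow\lim_i\bigvee_{j\geq-i}\Sigma^{j\rho}\EE(n-1).
\]
It suffices to check that the underlying maps become equivalences after coning off $v_0,\dots,v_{n-2}$ and inverting $v_{n-1}$. The map to $\Pi$ is already an equivalence modulo $2$. After coning off, the last map is the localization $\F_2[v_{n-1}]((x))\to\F_2[v_{n-1}^{\pm1}]((x))$.

For the first map we repeat a calculation from \cite[Section 2]{AMS98}. Modulo $v_0,\dots,v_{n-2}$, the ring $X_0$ becomes $\F_2[[y_n]]$, and $y_{n-1}$ is a uniformizer. In the target, $[2](x)/x^{2^{n-1}}$ is congruent to $v_{n-1}$ modulo $x$. By Lemma \ref{lem:tate}, the target has coefficients $\F_2[v_n^{\pm1}]((x))$, which in degree zero is $\F_2((y_n))$. So this map is also the localization at $v_{n-1}$, and the claim holds.

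Finally, $\pi_{\lambda_{n-1}+\sigma}\EE(n-1)$ contains an invertible class \cite{KW07}. It gives equivalences $(\Sigma^{j\rho}\EE(n-1))^{C_2}\simeq\Sigma^{(1-\lambda_{n-1})j}ER(n-1)$. Part (2) now follows by taking fixed points in Theorem \ref{thm:main}.
\end{proof}

\section{Failure of integral blueshift}\label{sec:failure}

Both parts of Theorem \ref{thmD} come from the same primary obstruction.

\begin{lem}\label{lem:primary}
Let $Z$ be an $M$-module, and suppose that $c\colon S^0\to Z$ extends over $B$. Then the image of $c$ in $\pi_0(Z/I)$ lies in the image of the boundary map
\[
\partial\colon\pi_{(p^n-1)\rho+1}\bigl(Z/(I,v_n)\bigr)\longrightarrow\pi_0(Z/I).
\]
\end{lem}

\begin{proof}
The extension gives an $M$-linear map $M\wedge B\to Z$ that sends $1$ to $c$. In $(M\wedge B)_*$ we have $\eta_R(v_n)\cdot1=0$. By \eqref{eq:invariance}, it follows that $v_nc\in IZ_*$. So $v_n$ kills the image of $c$ in $Z/I$.
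\end{proof}

We apply the lemma to Tate constructions of $E$. They are exact functors, and $E/(I,v_n)=H$.

\begin{proof}[Proof of Theorem \ref{thmD}]
(1) Work in setting (R), and suppose that the unit of $E^{t\Sigma_2}$ extends over $B$. Lemma \ref{lem:primary} gives a class $z\in\pi_{2^n+(2^n-1)\sigma}H^{t\Sigma_2}$ with $\partial z=1$ in $\pi_0(E/I)^{t\Sigma_2}$.

The restriction map of $\underline{\F}_2$ is bijective, so $(\Sigma^{-\sigma}H)^{C_2}=0$. The ordinary Tate construction commutes with fixed points and suspensions, so $\pi_{i+\sigma}H^{t\Sigma_2}=0$ for all $i$. Let $a_\sigma\in\pi_{-\sigma}S^0$ be the Euler class, and let $r=2^n-2$. Then $a_\sigma^rz=0$. Applying $\partial$ shows that $a_\sigma^r\cdot1$ vanishes in $(E/I)^{t\Sigma_2}$, and hence in $H^{t\Sigma_2}$.

However, $a_\sigma^r$ is nonzero in $\pi_0$ of $(\Sigma^{r\sigma}H)^{C_2}$. This spectrum is a finite wedge of suspensions of $H\F_2$, so its homotopy injects into the homotopy of its Tate construction. This is a contradiction.

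(2) Work in setting (C), and suppose that the unit of $E^{tG}$ extends over $B$. Choose subgroups $C\subset P\subseteq G$ of orders $p$ and $p^2$. The unit of $E^{tP}$ then also extends over $B$. Lemma \ref{lem:primary} gives $z\in\widehat H^{1-2p^n}(P;\F_p)$ with $\partial z=1$.

The group $P$ is abelian, so every character of $C$ extends to $P$. Restriction from $P$ to $C$ is therefore surjective in nonnegative even degrees. Restriction followed by corestriction is multiplication by $p$, so corestriction is zero in these degrees. By Tate duality, restriction is zero in negative odd degrees. Thus $z$ restricts to zero, and $1=0$ in $\pi_0(E/I)^{tC}$. This is impossible, since $1\neq0$ in $\widehat H^0(C;\F_p)$.

Finally, $B$ has a unital multiplication up to homotopy \cite{Str99}. So $B$ acts unitally on any product of suspensions of $B^\wedge_p$, and every class in $\pi_0$ of such a product extends over $B$. Hence $E^{tG}$ is not such a product.
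\end{proof}

\end{document}
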